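# Counting incompressible hypersurfaces in hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be an orientable hyperbolic $(n+1)$-manifold of finite volume, $n\ge 3$. It will be shown that the closed orientable aspherical incompressible hypersurfaces in $M$ which are atoroidal and have volume at most $V$ determine at most $\operatorname{vol}(M)\,V^{CV}$ conjugacy classes of subgroups of $\pi_1M$, where $C$ depends only on $n$. The same holds with simplicial volume in place of volume. For closed arithmetic manifolds of simplest type there is a lower bound $V^{cV}$, even for commensurability classes. This answers a question of Han and Jiang. The method also shows that if a closed aspherical $n$-manifold has the fundamental group of a nonelementary hyperbolic $(n+1)$-manifold, then its Betti numbers are bounded linearly by its simplicial volume.

## 1. Introduction

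Fix an integer $n\ge 3$. All hyperbolic manifolds below are complete, connected and orientable. A *hypersurface* in a hyperbolic $(n+1)$-manifold $M$ is a pair $F=(\Sigma,f)$, where $\Sigma$ is a smooth closed connected orientable aspherical $n$-manifold and $f:\Sigma\to M$ is piecewise smooth. It is *incompressible* if $f_*:\pi_1\Sigma\to\pi_1M$ is injective, and the image of $f_*$ is then called the *group* of $F$. It is *atoroidal* if $\pi_1\Sigma$ contains no copy of $\mathbb Z^{n-1}$. An incompressible hypersurface whose group has no parabolic elements is atoroidal, so this condition is automatic when $M$ is closed.

There are two natural substitutes for the genus of a surface. One is the volume $\operatorname{vol}(F)$, counted with multiplicity. The other is the simplicial volume $\|\Sigma\|$ of [Gr1]. To treat both at once, define the *size* of $F$ to be
$$|F|=\min\{\operatorname{vol}(F),\ v_n\|\Sigma\|\},$$
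where $v_n$ is the supremum of the volumes of geodesic simplices in $\mathbb H^n$. If $\Sigma$ is hyperbolic then $v_n\|\Sigma\|$ is its hyperbolic volume.

Denote by $\mathcal N(M,V)$ the number of conjugacy classes of groups of atoroidal incompressible hypersurfaces in $M$ of size at most $V$. Denote by $\mathcal N'(M,V)$ the number of their commensurability classes. Here two subgroups of $\pi_1M$ are *commensurable* if they have finite index subgroups which are conjugate in $\pi_1M$.

For surfaces in 3-manifolds these numbers have been studied in detail. Thurston [Th, §8.8] showed that there are only finitely many conjugacy classes of genus $g$ surface subgroups without parabolics. For closed $M$, Masters [Ma] gave an upper bound $g^{cg}$, and Kahn and Marković [KM] obtained upper and lower bounds of the form $(cg)^{2g}$. Han, Rao and Wan [HRW] extended the latter to quasi-Fuchsian surfaces in cusped manifolds. Han and Jiang [HJ, Question 5.18] asked for an upper bound on the growth of incompressible hypersurfaces in finite volume hyperbolic manifolds of higher dimension.

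The arguments for surfaces triangulate a pleated surface of bounded area, and this is not available when $n\ge3$. For a fixed $\Sigma$ and a closed $M$, finiteness follows from a general theorem on hyperbolic groups [De]. However, a bound on the size of $F$ gives no a priori bound on the topology of $\Sigma$. The following theorem answers the question.

**Theorem 1.1.** *There is a constant $C$, depending only on $n\ge3$, such that for every hyperbolic $(n+1)$-manifold $M$ of finite volume and every $V\ge 2$,*
$$\mathcal N(M,V)\le \operatorname{vol}(M)\,V^{CV}.$$

The proof is in Section 2. The hypersurfaces need not be hyperbolic, their groups need not be geometrically finite, and $C$ does not depend on the injectivity radius of $M$. For fixed $V$ the bound is linear in $\operatorname{vol}(M)$. In dimension three, the bound of Lackenby and Tsvietkova [LT] for embedded essential surfaces is a polynomial in $\operatorname{vol}(M)$ whose degree grows with the genus.

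The next theorem shows that the rate of growth is correct, up to the constant in the exponent. It is a special case of Theorem 3.1.

**Theorem 1.2.** *Let $M$ be a closed arithmetic hyperbolic $(n+1)$-manifold of simplest type. Then there is a constant $c>0$ such that, for all large $V$,*
$$V^{cV}\le \mathcal N'(M,V)\le \mathcal N(M,V).$$

The factor $\operatorname{vol}(M)$ in Theorem 1.1 cannot be improved either, and the theorem fails if the hypersurfaces are not required to be aspherical or atoroidal. See Theorem 3.5 and the remarks preceding it.

The proof of Theorem 1.1 also gives information about $\Sigma$ itself. Gromov [Gr2, p. 232] asked whether the simplicial volume of a closed aspherical manifold controls its Euler characteristic and its $L^2$-Betti numbers; see [LMR, BFR] for the known cases. If $\Sigma$ is hyperbolic then its Betti numbers and the rank of its fundamental group are at most linear in its volume [BGS, Ge]. We extend this to the case that $\pi_1\Sigma$ acts on a hyperbolic space of one more dimension.

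**Theorem 1.3.** *There is a constant $C'$, depending only on $n$, with the following property. Let $\Sigma$ be a smooth closed orientable aspherical $n$-manifold such that $\pi_1\Sigma$ is isomorphic to a discrete subgroup of $\operatorname{Isom}^+(\mathbb H^{n+1})$ and is not virtually abelian. Then for every field $\mathbb F$,*
$$\operatorname{rank}(\pi_1\Sigma)\le C'\|\Sigma\|\qquad\text{and}\qquad \sum_j b_j(\Sigma;\mathbb F)\le C'\|\Sigma\|.$$

This is proved in Section 4, where Gromov's question is answered for these manifolds in Corollary 4.1.

## 2. Proof of Theorem 1.1

Let $M=\mathbb H^{n+1}/\Gamma$. We do not assume that $M$ has finite volume until the end of the section. For a subgroup $K$ of $\Gamma$ put $M_K=\mathbb H^{n+1}/K$, and for $Z\subset M$ denote by $Z_K$ its preimage in $M_K$. Write $d_\gamma(x)=d(x,\gamma x)$. All balls are open.

We recall some standard facts; see [Ra]. Each nontrivial element of $\Gamma$ lies in a unique maximal elementary subgroup. A nontrivial elementary subgroup $P$ is either an infinite cyclic loxodromic group or a parabolic group. In the second case, use the upper half space model with $P$ fixing $\infty$. By Bieberbach's theorem there is a $P$-invariant affine subspace $E\subset\mathbb R^n$ on which $P$ acts cocompactly and a finite index subgroup acts by translations. Thus every elementary subgroup is the fundamental group of a closed flat manifold of dimension at most $n$. By the Margulis lemma there is an $\epsilon=\epsilon(n)>0$ such that for each $x$ the elements $\gamma$ with $d_\gamma(x)<2\epsilon$ generate an elementary group.

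We need a thick-thin decomposition with smooth boundary, and use a function of the kind introduced in [BGS]. Choose a smooth nonincreasing function $\eta$ which equals $1$ on $[0,\epsilon/2]$ and $0$ on $[\epsilon,\infty)$. The locally finite sum
$$\beta(x)=\sum_{\gamma\ne1}\eta(d_\gamma(x))$$
defines a smooth function on $M$. Fix a regular value $s\in(0,1)$ of $\beta$, and put
$$N=\{\beta\le s\},\qquad T=\{\beta\ge s\},\qquad T^+=\{x \mid d_\gamma(\tilde x)<2\epsilon\text{ for some }\gamma\neq1\},$$
where $\tilde x$ is a lift of $x$. Over a point of $N$ we have $d_\gamma>\epsilon/2$ for all $\gamma\ne1$. Over a point of $T$ we have $d_\gamma<\epsilon$ for some $\gamma\ne1$.

**Lemma 2.1.** *For any subgroup $K$ of $\Gamma$, each component of $T_K$ and of $T^+_K$ is aspherical, and its fundamental group is an elementary subgroup of $K$.*

*Proof.* Let $Z$ be the preimage of $T$ or of $T^+$ in $\mathbb H^{n+1}$. For a maximal elementary subgroup $P$, define $Z_P$ in the same way as $Z$, using only the elements of $P$. By the Margulis lemma $Z$ is the disjoint union of the $Z_P$, and these are open in $Z$. A nonempty $Z_P$ has stabilizer $P$, so it suffices to show that it is contractible. Note that if $x\in Z_P$ and $d_\gamma(y)\le d_\gamma(x)$ for all $\gamma\in P$, then $y\in Z_P$.

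If $P$ is loxodromic, each $d_\gamma$ with $\gamma\in P$ is constant on the axis, and does not increase when a point moves perpendicularly towards the axis. Hence $Z_P$ contains the axis and deformation retracts to it.

If $P$ is parabolic, no $d_\gamma$ with $\gamma\in P$ increases when a point moves vertically upwards, or horizontally and perpendicularly towards $E$. Some nontrivial element of $P$ acts on $E$ as a translation, so $Z_P$ contains $E\times[t,\infty)$ for large $t$. The two motions give a deformation retraction of $Z_P$ to this set. $\square$

Put $r=\epsilon/20$. The injectivity radius at each point of $N$ is greater than $5r$. Choose a maximal subset $X$ of $N$ whose points are at distance at least $r$ from each other. Let $v(t)$ be the volume of a ball of radius $t$ in $\mathbb H^{n+1}$, and let $D$ be the integer part of $v(5r/2)/v(r/2)$. For any subgroup $K$ we have the following.

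(i) The balls $B(x,r)$, $x\in X_K$, cover $N_K$, and their nonempty intersections are isometric to convex subsets of $\mathbb H^{n+1}$.

(ii) Each ball of radius $2r$ in $M_K$ contains at most $D$ points of $X_K$.

(iii) If $B(x,r)$ meets $T_K$ then it lies in $T_K^+$, because $\epsilon+4r<2\epsilon$.

Now let $F=(\Sigma,f)$ be an incompressible hypersurface with group $H$. The map $f$ lifts to a homotopy equivalence $\Sigma\to M_H$, so $H_n(M_H)\cong\mathbb Z$. Homology has integer coefficients unless otherwise stated. For $K\le H$, the manifold $M_K$ is homotopy equivalent to the corresponding cover of $\Sigma$. Therefore
$$\text{the image of } H_n(M_K)\to H_n(M_H)=\mathbb Z \text{ is }
\begin{cases}[H:K]\,\mathbb Z&\text{if }[H:K]<\infty,\\ 0&\text{otherwise.}\end{cases}\tag{1}$$

**Lemma 2.2.** *Let $W$ be an oriented $(n+1)$-manifold, possibly disconnected or with boundary, such that $H_n(W,\partial W)\cong\mathbb Z$. Let $Y$ be a compact connected oriented properly embedded $n$-submanifold of $W$. If $[Y]\ne0$ then $[Y]$ is a generator.*

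*Proof.* If $Y$ does not separate the component of $W$ containing it, some loop crosses $Y$ exactly once. If it does separate, both sides are noncompact because $[Y]\ne0$, so some proper line crosses $Y$ exactly once. In either case the intersection number with this curve is a homomorphism $H_n(W,\partial W)\to\mathbb Z$ sending $[Y]$ to $\pm1$. $\square$

The next lemma takes the place of pleated surfaces. The use of level sets to pass from real cycles to embedded ones is familiar in codimension one; compare [BD, §3]. Here the function is smoothed at a fixed scale first, so that we control the number of balls which a level set meets.

**Lemma 2.3.** *There is a constant $A=A(n)$ such that $M_H$ contains a closed connected oriented embedded $n$-submanifold $Y$ which represents a generator of $H_n(M_H)$, is transverse to $\partial N_H$, and meets at most $A|F|$ of the balls $B(x,r)$, $x\in X_H$.*

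*Proof.* Each class in $H_n(M_H)\cong H^1_c(M_H)$ is represented by a closed oriented embedded submanifold. Taking a component and using Lemma 2.2, we find a connected one, $Y_0$, which represents a generator. If $Y_0$ were nonseparating, the intersection number with it would be a surjection $H\to\mathbb Z$ whose kernel contains the image of $\pi_1Y_0$, contradicting (1). Hence $Y_0$ is the oriented boundary of a closed region $\Omega$. Neither $\Omega$ nor its complement has compact closure.

For a smooth real singular $n$-cycle $z=\sum a_i\sigma_i$, let $\mu$ be the measure on $M_H$ obtained by adding the volume measures of the $\sigma_i$ with weights $|a_i|$. Call its total measure $m$ the *mass* of $z$. The lift of $f$ gives a cycle of mass $\operatorname{vol}(F)$ representing $\pm[Y_0]$. Straightening the image of a real fundamental cycle $\sum a_i\sigma_i$ of $\Sigma$ gives one of mass at most $v_n\sum|a_i|$. Thus for any $\delta>0$ we may choose $z$ homologous to $Y_0$ with $m\le |F|+\delta$. Triangulate $Y_0$, and choose a smooth real singular chain $b$ with $\partial b=z-Y_0$.

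Fix a smooth function $\kappa\ge0$ on $[0,\infty)$, constant near $0$ and supported in $[0,r)$, such that the form $\kappa(d(\tilde x,\cdot))\,d\mathrm{vol}$ on $\mathbb H^{n+1}$ has integral $1$. For $x\in M_H$ with lift $\tilde x$, let $\theta_x$ be the push-forward of this form to $M_H$. Define a smooth function on $M_H$ by
$$u(x)=\int_\Omega\theta_x+\int_b\theta_x .$$
Outside a compact set, $u$ equals $1$ on $\Omega$ and $0$ off $\Omega$.

We estimate $du$ at a point $x$ within distance $r$ of $N_H$. The ball $B(x,r)$ is embedded, and we identify it with a lift. Let $x(t)$ be a unit speed geodesic with $x(0)=x$, and let $\xi$ be the Killing field of $\mathbb H^{n+1}$ generating the translations along it. These translations carry $\theta_x$ to $\theta_{x(t)}$, so by Cartan's formula
$$\frac{d}{dt}\Big|_{t=0}\theta_{x(t)}=d\omega,\qquad \omega=-\iota_\xi\theta_x .$$
The $n$-form $\omega$ is supported in $B(x,r)$, where $|\xi|\le\cosh r$. Hence $|\omega|\le c_1$, where $c_1=\cosh r\cdot\max\kappa$. By Stokes' theorem,
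$$\frac{d}{dt}\Big|_{t=0}u(x(t))=\int_{Y_0}\omega+\int_{z-Y_0}\omega=\int_z\omega .$$
It follows that $|du_x|\le c_1\,\mu(B(x,r))$.

Consequently, for $x\in X_H$ the set $u(B(x,r))$ is an interval of length at most $2rc_1\,\mu(B(x,2r))$. Let $k(t)$ be the number of $x\in X_H$ for which this interval contains $t$. By (ii),
$$\int_0^1k(t)\,dt\le 2rc_1\sum_{x\in X_H}\mu(B(x,2r))\le Am,\qquad A=2rc_1D.$$
So $k(t)\le Am$ for a set of $t\in(0,1)$ of positive measure. By Sard's theorem one such $t$ is a regular value of both $u$ and $u|_{\partial N_H}$. Since $k(t)$ is an integer, we have $k(t)\le A|F|$ provided that $\delta$ was chosen small enough.

The level set $u^{-1}(t)$ is compact and meets exactly $k(t)$ of the balls. It bounds the region $\{u\ge t\}$, which agrees with $\Omega$ outside a compact set, so it is homologous to $Y_0$. Let $Y$ be a component of it with nonzero homology class. By Lemma 2.2, $[Y]$ is a generator. $\square$

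**Lemma 2.4.** *If $F$ is atoroidal, then $Y\cap N_H$ has a component $Y'$ such that $\pi_1Y'\to\pi_1M_H=H$ is surjective.*

*Proof.* Let $K$ be any subgroup of $H$. Since $K$ contains no $\mathbb Z^{n-1}$, Lemma 2.1 shows that each component of $T_K$ is homotopy equivalent to a closed flat manifold of dimension at most $n-2$, possibly a point. Hence $H_n(T_K)=H_{n-1}(T_K)=0$, and we have isomorphisms
$$H_n(M_K)\cong H_n(M_K,T_K)\cong H_n(N_K,\partial N_K)\tag{2}$$
which commute with the covering projections.

In particular $Y\cap N_H$ represents a generator of $H_n(N_H,\partial N_H)\cong\mathbb Z$. Some component $Y'$ has nonzero class, which is a generator by Lemma 2.2. Now take $K$ to be the image of $\pi_1Y'$. Then $(Y',\partial Y')$ lifts to $(N_K,\partial N_K)$, so by (2) the map $H_n(M_K)\to H_n(M_H)$ is surjective. By (1), $K=H$. $\square$

It remains to count graphs, much as in [BGLM] and [Ma].

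*Proof of Theorem 1.1.* Let $F$ be atoroidal with $|F|\le V$, and let $k$ be the integer part of $AV$. Let $Y'$ be as in Lemma 2.4, and let $X'$ be the set of $x\in X_H$ such that $B(x,r)$ meets $Y'$. By Lemma 2.3, $X'$ has at most $k$ points. The union $U$ of the corresponding balls is connected and contains $Y'$.

Form a graph $G$ with vertex set $X'$ by joining two vertices whenever their balls meet. Map it to $M_H$ by sending each edge to the geodesic segment of length less than $2r$ between its endpoints. By (i), each loop in $U$ based at a vertex is homotopic to the image of a loop in $G$. Therefore the image of $\pi_1G$ in $\pi_1M$ is $H$, up to conjugacy.

By (ii), at most $D$ geodesic segments of length less than $2r$ run from a given point of $X$ to other points of $X$. Label them once and for all by distinct numbers in $\{1,\dots,D\}$. Projection to $M$ then gives distinct labels to the edges leaving each vertex of $G$. Number the vertices of $G$ starting from $1$, and record

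(a) the image in $X$ of the first vertex;

(b) the function $\{1,\dots,k\}\times\{1,\dots,D\}\to\{0,\dots,k\}$ which sends $(i,l)$ to the endpoint of the edge leaving vertex $i$ with label $l$, and to $0$ if there is no such edge.

Since $G$ is connected, these data determine $G$ and its map to $M$, and hence the conjugacy class of $H$. The balls $B(x,r/2)$, $x\in X$, are embedded and disjoint, so $X$ has at most $\operatorname{vol}(M)/v(r/2)$ points. Thus
$$\mathcal N(M,V)\le \frac{\operatorname{vol}(M)}{v(r/2)}\,(AV+1)^{DAV}.$$
As $r$, $A$ and $D$ depend only on $n$, this is at most $\operatorname{vol}(M)V^{CV}$ for all $V\ge2$, with $C=C(n)$. $\square$

## 3. Bent hypersurfaces and lower bounds

In this section hypersurfaces are built from totally geodesic pieces. Cutting and pasting finite covers of two crossing surfaces is the source of the lower bounds in [Ma] and [KM]. In higher dimensions, Han and Jiang [HJ] used cutting and pasting to obtain incompressible hypersurfaces which are not totally geodesic. Our task is to show that the construction gives enough commensurability classes.

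**Theorem 3.1.** *Let $M=\mathbb H^{n+1}/\Gamma$ have finite volume. Suppose there are distinct intersecting hyperplanes $\Pi_1,\Pi_2$ in $\mathbb H^{n+1}$ such that the stabilizer of $\Pi_i$ in $\Gamma$ acts cocompactly on $\Pi_i$ for $i=1,2$. Then there is a constant $c>0$ such that $\mathcal N'(M,V)\ge V^{cV}$ for all large $V$.*

The hypersurfaces constructed will be hyperbolic manifolds with convex cocompact groups, and will satisfy $\operatorname{vol}(F)=v_n\|\Sigma\|$. So the bound holds for volume and for simplicial volume separately.

If $M$ is closed and arithmetic of simplest type, the hyperplane orthogonal to any spacelike vector defined over the ground field has a cocompact stabilizer [Mi]. Such hyperplanes are dense, so Theorem 1.2 follows from Theorem 3.1.

Put $L=\Pi_1\cap\Pi_2$. The first lemma is a separability argument of the kind used by Long [Lo] and Lubotzky [Lub].

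**Lemma 3.2.** *For any $R>0$ there are subgroups $K_1,K_2$ of $\Gamma$, with $K_i$ preserving each side of $\Pi_i$ and acting cocompactly on $\Pi_i$, which have the following properties. Here $K=K_1\cap K_2$, $W_i=\Pi_i/K_i$ and $S=L/K$.*

*(1) $S$ is compact, and $d(gL,L)\ge R$ for all $g\in K_i-K$. In particular $S$ is a two-sided embedded submanifold of both $W_1$ and $W_2$.*

*(2) $W_i$ contains a closed connected two-sided $(n-1)$-submanifold $S_i'$, disjoint from $S$, such that $W_i-(S\cup S_i')$ is connected.*

*Proof.* In the hyperboloid model, let $G_i$ be the stabilizer in $\Gamma$ of a unit normal vector of $\Pi_i$, and let $G=G_1\cap G_2$. The manifold $L/G$ is a component of the fiber product of $\Pi_1/G_1$ and $\Pi_2/G_2$ over $M$, so it is compact.

The entries of the two vectors and of the elements of $\Gamma$ lie in a finitely generated subring of $\mathbb R$, which is residually finite. An element $g\in\Gamma-G$ moves one of the two vectors, and still does so modulo some ideal of finite index. Hence any finite subset of $\Gamma-G$ is disjoint from $G\Gamma'$ for some finite index normal subgroup $\Gamma'$ of $\Gamma$. We will take $K_i=G_i\cap\Gamma'$ for a suitable $\Gamma'$.

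Since $L/G$ is compact, the elements $g\in G_i-G$ with $d(gL,L)<R$ lie in finitely many double cosets $GgG$. Choose $\Gamma'$ so that $G\Gamma'$ misses a representative of each. Then (1) holds, and it continues to hold if $\Gamma'$ is made smaller.

The $K_i$-translates of $L$ cut $\Pi_i$ into convex regions. Each region is bounded by at least three translates, since otherwise it would contain arbitrarily large balls, whereas $K_i$ acts cocompactly. For each $i$ and each of the two regions adjacent to $L$, choose three distinct boundary components $g_1L,g_2L,g_3L$ with $g_j\in K_i$. Choose $\Gamma''\subset\Gamma'$, normal and of finite index in $\Gamma$, so that $g_j^{-1}g_l\notin G\Gamma''$ for $j\ne l$ in all these cases.

Consider the regular cover $W_i''=\Pi_i/(G_i\cap\Gamma'')$ of $W_i$, and the finite connected graph dual to the preimage of $S$. The covering group acts transitively on the edges. By (1) the stabilizer of $L$ in $K_i$ is $K$, so $g_1L,g_2L,g_3L$ project to distinct edges. Hence every vertex has valence at least three, and the graph has first Betti number at least two. By transitivity every edge lies on a cycle. We can therefore remove the edge corresponding to $L$, and then one more edge, without disconnecting the graph. Replacing $\Gamma'$ by $\Gamma''$ gives (2). $\square$

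We will use the following standard fact, which follows from the local-to-global principle and the stability of quasi-geodesics [CDP, Chapter 3].

$(*)$ *There are constants $R_0,\lambda,\Delta$ with the following property. A piecewise geodesic arc, ray or line in $\mathbb H^{n+1}$, which turns by at most $\pi/2$ at each corner and has length at least $R_0$ between consecutive corners, is a $(\lambda,\lambda)$-quasi-geodesic. It is within Hausdorff distance $\Delta$ of the geodesic with the same endpoints.*

Label the halves $\Pi_i^\pm$ of $\Pi_i$ bounded by $L$ so that the angle $\alpha$ between $\Pi_1^+$ and $\Pi_2^+$ is at most $\pi/2$. Fix a point $o\in L$, and choose $R\ge R_0$ so that

(a) $\sinh R\,\sin\alpha>\sinh\Delta$;

(b) the set $\Theta=(\Pi_1^+\cup\Pi_2^-)\cap B(o,R)$ does not lie within distance $2\Delta$ of any hyperplane.

Condition (b) holds for large $R$. Otherwise, by compactness, all of $\Pi_1^+\cup\Pi_2^-$ would lie within distance $2\Delta$ of a single hyperplane, which would then equal both $\Pi_1$ and $\Pi_2$. Apply Lemma 3.2 with this $R$.

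Cut $W_1$ along $S\cup S_1'$ and take $d$ copies of the resulting connected block. Let $\sigma$ be a permutation of $\{1,\dots,d\}$. Glue the positive side of $S_1'$ in block $j$ to the negative side of $S_1'$ in block $j+1$ (mod $d$), and the positive side of $S$ in block $j$ to the negative side of $S$ in block $\sigma(j)$. This gives a connected $d$-fold cover $W_\sigma$ of $W_1$.

We identify $S$ with its lift in $W_\sigma$ which has block $1$ on its positive side. This lift is nonseparating. Write $W_\sigma=\Pi_1/K_\sigma$, where $K\le K_\sigma\le K_1$ and $L$ projects to $S$. The subgroup $K_\sigma$ determines block $1$, then the numbering of all the blocks, and then $\sigma$.

Now cut $W_\sigma$ and $W_2$ along $S$, and glue the positive side of each to the negative side of the other. The result is a closed connected orientable hyperbolic $n$-manifold $\Sigma_\sigma$ of volume
$$V_d=d\operatorname{vol}(W_1)+\operatorname{vol}(W_2).$$
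The immersions of $W_\sigma$ and $W_2$ in $M$ agree on $S$, so they define a map $f_\sigma:\Sigma_\sigma\to M$ of volume $V_d$. It is totally geodesic except along the two copies of $S$, where it is bent by the angle $\alpha$.

Call the lifts of these two copies to the universal cover $\mathbb H^n$ of $\Sigma_\sigma$ the *walls*. By Lemma 3.2(1), distinct walls are at distance at least $R$. So a lift $\tilde f_\sigma:\mathbb H^n\to\mathbb H^{n+1}$ takes every geodesic to a path as in $(*)$, and is a $(\lambda,\lambda)$-quasi-isometric embedding. Thus $(\Sigma_\sigma,f_\sigma)$ is an atoroidal incompressible hypersurface of size $V_d$. Its group $H_\sigma$ is convex cocompact, and $\tilde f_\sigma$ extends to a homeomorphism from $\partial\mathbb H^n$ to the limit set $\Lambda_\sigma$ of $H_\sigma$.

Let $P_\sigma$ be the closure of the component of $\Pi_1-K_\sigma L$ adjacent to $L$ on its positive side. We normalize $\tilde f_\sigma$ so that it maps one wall onto $L$, one adjacent region $\tilde P$ isometrically onto $P_\sigma$, and the other adjacent region into $\Pi_2^-$. The image $Z_\sigma$ of $\tilde f_\sigma$ then contains $\Theta$.

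**Lemma 3.3.** *The limit set $\Lambda_\sigma$ determines $\sigma$.*

*Proof.* Let $\zeta\in\partial\mathbb H^n$ be a point which is not in the closure of $\tilde P$. It lies beyond some wall bounding $\tilde P$. Consider the ray which starts perpendicularly from this wall and ends at $\zeta$. Its image starts on $\Pi_1$ and runs for length at least $R$ along a geodesic making the angle $\alpha$ with $\Pi_1$. By (a) it gets farther than $\Delta$ from $\Pi_1$, so by $(*)$ its endpoint is not in $\partial\Pi_1$.

Therefore $\Lambda_\sigma\cap\partial\Pi_1$ is the ideal boundary of $P_\sigma$. The components of its complement in $\partial\Pi_1$ are round balls, one for each boundary component of $P_\sigma$. So $\Lambda_\sigma$ determines the set
$$J=\{g\in K_1\mid gL\text{ is a boundary component of }P_\sigma\}.$$
Each boundary component is a $K_\sigma$-translate of $L$, and the stabilizer of $L$ in $K_1$ is $K\le K_\sigma$. Hence $J\subset K_\sigma$. On the other hand, $S$ splits $K_\sigma$ as an HNN extension, and $J$ contains both the vertex group, which is the stabilizer of $P_\sigma$ in $K_\sigma$, and a stable letter. So $J$ generates $K_\sigma$, which determines $\sigma$. $\square$

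**Lemma 3.4.** *There is a finite set $\Phi\subset\Gamma$, independent of $d$, such that if $\gamma\in\Gamma$ and $\gamma\Lambda_\tau=\Lambda_\sigma$ for permutations $\sigma,\tau$, then $\gamma\in H_\sigma\Phi$.*

*Proof.* By $(*)$, each point of $\gamma Z_\tau$ is within distance $\Delta$ of a geodesic with both endpoints in $\Lambda_\sigma$, and hence within distance $2\Delta$ of $Z_\sigma$. Choose $y\in\mathbb H^n$ with $d(\tilde f_\sigma(y),\gamma o)\le2\Delta$. Each point of $\gamma\Theta$ is within distance $2\Delta$ of some point $\tilde f_\sigma(y')$, and for such a point
$$d(y,y')\le\rho:=\lambda(R+4\Delta+\lambda).$$
If no wall came within distance $\rho$ of $y$, all these points $\tilde f_\sigma(y')$ would lie in one hyperplane, contradicting (b). So $y$ is within distance $\rho$ of a wall.

Both copies of $S$ in $\Sigma_\sigma$ lie in the piece obtained by cutting $W_2$ along $S$. This piece is connected, and its diameter $\rho'$ does not depend on $d$ or $\sigma$. Since $\tilde f_\sigma$ does not increase distances, there is an $h\in H_\sigma$ with $d(\gamma o,ho)\le2\Delta+\rho+\rho'$. We may thus take
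$$\Phi=\{g\in\Gamma\mid d(go,o)\le2\Delta+\rho+\rho'\}.\qquad\square$$

*Proof of Theorem 3.1.* Fix $\sigma$, and suppose $H_\tau$ is commensurable with $H_\sigma$. Then $\gamma\Lambda_\tau=\Lambda_\sigma$ for some $\gamma\in\Gamma$. By Lemma 3.4, $\Lambda_\tau=g^{-1}\Lambda_\sigma$ for some $g\in\Phi$. By Lemma 3.3 this leaves at most $|\Phi|$ possibilities for $\tau$. Hence
$$\mathcal N'(M,V_d)\ge d!/|\Phi|.$$
By Stirling's formula the theorem holds for any positive $c<1/\operatorname{vol}(W_1)$. $\square$

We now turn to the other features of Theorem 1.1. By [Mi], in each dimension there is a closed hyperbolic manifold $M$ containing an embedded two-sided nonseparating totally geodesic hypersurface. The dual $q$-fold cyclic cover has volume $q\operatorname{vol}(M)$ and contains $q$ disjoint copies of the hypersurface. Their groups are not conjugate, since each group determines its hyperplane. So the linear dependence on the volume of the ambient manifold is optimal.

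Asphericity cannot be dropped. The boundary $S^1\times S^{n-1}$ of a thin neighborhood of any embedded homotopically nontrivial loop is $\pi_1$-injective and has arbitrarily small volume.

The next theorem shows that the atoroidal condition cannot be dropped either. It uses the tubing construction of [FF, CLR]. The corresponding result for surfaces is in [HRW].

**Theorem 3.5.** *For each $n\ge3$ there are a finite volume hyperbolic $(n+1)$-manifold $M$, a closed aspherical $n$-manifold $\Sigma$, and incompressible hypersurfaces $(\Sigma,f_j)$ in $M$ of bounded volume, whose groups lie in infinitely many conjugacy classes.*

*Proof.* Let $\Gamma$ be the principal congruence subgroup of level $3$ in $SO^+(n+1,1;\mathbb Z)$, and let $M=\mathbb H^{n+1}/\Gamma$. No element of $\Gamma$ has a nontrivial root of unity as an eigenvalue, so $M$ is a manifold whose cusp cross sections are flat tori.

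Let $e$ be a spacelike standard basis vector and let $\Pi=e^\perp$. For $\gamma\in\Gamma$ the product $\langle\gamma e,e\rangle$ is an integer congruent to $1$ mod $3$. Hence distinct translates of $\Pi$ are disjoint, and they have a $\Gamma$-invariant choice of positive side. They project to a properly embedded, noncompact, totally geodesic $n$-manifold $W$ of finite volume.

Choose cusp neighborhoods so small that a translate of $\Pi$ meets one of the corresponding horoballs only if it passes through its center. Removing them from $W$ leaves a compact aspherical manifold $W_0$, bounded by $\pi_1$-injective $(n-1)$-tori $S_1,\dots,S_q$. The double
$$\Sigma=W_0\cup(\partial W_0\times[0,1])\cup W_0$$
is closed, orientable and aspherical. Each $S_i$ lies in a cusp cross section. Choose a vector $w_i$ in the lattice of that cross section which is not parallel to $S_i$. For $j\ge3$, define $f_j$ to be the inclusion on each copy of $W_0$, and put $f_j(x,t)=x+tjw_i$ on $S_i\times[0,1]$. Shrinking the cusp neighborhoods does not change the group of $(\Sigma,f_j)$, and makes the volume of the tubes tend to zero. So we may assume that $f_j$ has volume at most $2\operatorname{vol}(W)+1$.

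Let $\mathcal T$ be the tree dual to the translates of $\Pi$. Assign to each point of $\mathbb H^{n+1}$ the vertex given by the region containing it. A point on a translate of $\Pi$ is assigned to the region on its positive side.

Let $g\in\pi_1\Sigma$ be nontrivial. If $g$ is conjugate into a copy of $\pi_1W_0$, its image in $\Gamma$ is nontrivial and fixes a vertex of $\mathcal T$. Otherwise $g$ is conjugate to the class of a loop $a_1b_1\cdots a_pb_p$, where each $b_l$ runs along an interval $\{x\}\times[0,1]$, and each $a_l$ is a path in a copy of $W_0$ which is not homotopic rel endpoints into $\partial W_0$. Lift the image of this loop to a bi-infinite path in $\mathbb H^{n+1}$.

A lift of $a_l$ lies in a translate of $\Pi$ and joins two distinct horospheres. It does not move in $\mathcal T$. A lift of $b_l$ is a straight segment in a horosphere. It traces a geodesic in $\mathcal T$ of length at least $j$, all of whose edges correspond to hyperplanes through the center of that horosphere. Two disjoint hyperplanes cannot share two ideal points, so consecutive geodesics have at most one edge in common. After cancelling backtracking, at least $j-2$ edges of each geodesic remain, and they form a line in $\mathcal T$. The image of $g$ translates this line by at least $j-2$.

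Therefore $(\Sigma,f_j)$ is incompressible, and the least positive translation length of its group on $\mathcal T$ is finite and at least $j-2$. This number is invariant under conjugation in $\Gamma$, so infinitely many conjugacy classes occur. $\square$

## 4. Simplicial volume and Betti numbers

Lemma 2.3 requires neither that $M$ have finite volume nor that $F$ be atoroidal. We now apply it to a hyperbolic manifold which is homotopy equivalent to $\Sigma$.

*Proof of Theorem 1.3.* Identify $\pi_1\Sigma$ with the given discrete group $\Gamma$. It is torsion free because $\Sigma$ is aspherical. Let $M=\mathbb H^{n+1}/\Gamma$, and let $f:\Sigma\to M$ be a smooth homotopy equivalence. Lemma 2.3 gives a connected submanifold $Y\subset M$ meeting $k$ of the balls $B(x,r)$, $x\in X$, where
$$k\le Av_n\|\Sigma\|.$$
The composition $Y\to M\simeq\Sigma$ has degree $\pm1$. Hence it is surjective on fundamental groups, and by Poincaré duality it is surjective on homology with coefficients in $\mathbb F$. Since $\Gamma$ is not virtually abelian, Lemma 2.1 shows that $Y$ is not contained in $T$.

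Let $U$ be the union of the $k$ balls, let $U_0$ be the union of those which meet $T$, and let $T_0$ be the union of the components of $T^+$ which meet $U_0$. By property (iii) in Section 2, $U_0\subset T_0$, and $T_0$ has at most $k$ components. Each component of $Y\cap T$ meets $\partial N$, so
$$Y\cap N\subset U,\qquad Y\cap\partial N\subset U_0,\qquad Y\cap T\subset T_0 .$$
It follows that the inclusion $Y\to M$ factors up to homotopy through the double mapping cylinder $Q$ of the inclusions $U\leftarrow U_0\to T_0$.

By (i) and (ii) in Section 2, $U$ and $U_0$ are homotopy equivalent to the nerves of their coverings by balls, and each nerve has at most $2^Dk$ simplices. By Lemma 2.1, each component of $T_0$ is homotopy equivalent to a closed flat manifold of dimension at most $n$. By Bieberbach's theorem there are only finitely many such homotopy types. Thus $Q$ is homotopy equivalent to a CW complex with at most $c_2k$ cells, where $c_2=c_2(n)$.

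The fundamental group of a component of $Q$ maps onto $\pi_1\Sigma$, and $H_*(Q;\mathbb F)$ maps onto $H_*(\Sigma;\mathbb F)$. Both inequalities therefore hold with $C'=c_2Av_n$. $\square$

**Corollary 4.1.** *Let $\Sigma$ be a smooth closed orientable aspherical $n$-manifold whose fundamental group is isomorphic to a discrete subgroup of $\operatorname{Isom}^+(\mathbb H^{n+1})$. Then*
$$|\chi(\Sigma)|\le\sum_j b_j^{(2)}(\Sigma)\le C'\|\Sigma\|.$$

*Proof.* The first inequality holds because $\chi$ is the alternating sum of the $L^2$-Betti numbers. These numbers vanish if $\pi_1\Sigma$ is virtually abelian, so assume that it is not. Being finitely generated and linear, $\pi_1\Sigma$ has a decreasing sequence of finite index normal subgroups with trivial intersection. Let $\Sigma_i$ be the corresponding covers and $d_i$ their degrees. Lück's approximation theorem [Lü] states that
$$b_j^{(2)}(\Sigma)=\lim_{i\to\infty} b_j(\Sigma_i;\mathbb Q)/d_i.$$
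Since $\|\Sigma_i\|=d_i\|\Sigma\|$, the result follows by applying Theorem 1.3 to each $\Sigma_i$. $\square$
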